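\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\di}[1]{\langle #1\rangle}
\newcommand{\pG}{\textup{(G)}}
\newcommand{\pK}{\textup{(K)}}
\newcommand{\pGx}{\textup{(G$^\times$)}}
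\newcommand{\pKx}{\textup{(K$^\times$)}}

\begin{document}
\title[A Khintchine-type theorem for smooth manifolds]
{A Khintchine-type theorem for arbitrary smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the convergence cases of the theorems of Khintchine, Groshev and Gallagher on any smooth submanifold of $\R^n$, assuming neither curvature nor analyticity. The only hypothesis is an explicit Diophantine condition on the osculating affine subspaces, and we show that it is optimal. We also characterize the strongly extremal smooth manifolds, and show that Groshev type is not inherited from an affine subspace by its non-degenerate submanifolds. The main tool is a variant of quantitative non-divergence with an almost sharp exponent.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the convergence theory of Diophantine approximation on smooth manifolds that may be degenerate in any way. We begin with notation. We write $\|\cdot\|$ for the supremum norm, $\di{t}$ for the distance from $t$ to $\Z$, and $|E|$ for the Lebesgue measure of a set $E$. Let $\V$ be the space of affine functions
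\[F(\y)=p+\q\cdot\y\]
on $\R^n$, and let $\La\subset\V$ be the lattice of those with integer coefficients. The letters $p,\q$ always denote the coefficients of $F$. If $L\subset\R^n$ is an affine subspace, possibly a point, then $\|F\|_L$ is the norm of the restriction $F|_L$. The choice of norm will not matter.

\begin{defn}
Let $H$ be either the standard height $\max(1,\|\q\|)^n$ or the multiplicative height $\Pi_+(\q)=\prod_i\max(1,|q_i|)$. Put
\[w_H(L)=\sup\{w>0:\ \|F\|_L<H(\q)^{-w}\text{ for infinitely many }F\in\La\},\]
with $\sup\emptyset=0$. We write $w(L)$ and $w^\times(L)$ in the two cases.
\end{defn}

If $w_H(L)<v$, then $\|F\|_L\gg H(\q)^{-v}$ for all non-zero $F\in\La$. A proper subspace of dimension $e$ can be written, after permuting coordinates, as $\{(\x,(1,\x)A):\x\in\R^e\}$. With $\q=(\q',\q'')\in\Z^e\times\Z^{n-e}$ one then has
\[\|F\|_L\asymp\|(p,\q')^t+A\q''\|.\]
Thus $nw(L)$ is the usual Diophantine exponent of the matrix $A$. For a point, $w^\times(\y)\ge w(\y)\ge1$ by Dirichlet's theorem. A manifold is \emph{extremal} if $w(\y)=1$ almost everywhere on it, and \emph{strongly extremal} if $w^\times(\y)=1$ almost everywhere.

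Throughout, $U\subset\R^d$ is open and $\f:U\to\R^n$ is of class $C^\infty$.

\begin{defn}
The osculating subspace of $\f$ at $\x$ is
\[L_\x=\f(\x)+\operatorname{span}\{\partial^\nu\f(\x):|\nu|\ge1\}.\]
\end{defn}

One calls $\f$ \emph{non-degenerate in $L$} if $\f(U)\subset L$ and $L_\x=L$ almost everywhere. It is \emph{$l$-non-degenerate in $L$} if derivatives of order at most $l$ suffice for this.

We consider four inequalities, in the unknown $\q\in\Z^n\setminus\{0\}$ or $k\in\N$. Each comes with a series:
\[
\begin{array}{lll}
\pG & \di{\q\cdot\y}<\psi(\|\q\|), & \sum_k k^{n-1}\psi(k);\\[3pt]
\pK & \max_i\di{ky_i}<\psi(k),\qquad & \sum_k\psi(k)^n;\\[3pt]
\pGx\quad & \di{\q\cdot\y}<\Psi(\q), & \sum_\q\Psi(\q);\\[3pt]
\pKx & \prod_i\di{ky_i}<\psi(k), & \sum_k\psi(k)(\log k)^{n-1}.
\end{array}
\]
Here $\psi\ge0$ is non-increasing, and $\Psi\ge0$ is a non-increasing function of each of $|q_1|,\dots,|q_n|$, for example $\psi(\Pi_+(\q))$.

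\begin{defn}
The map $\f$ has one of these four properties on a set $X\subset U$ if, whenever the series converges, the inequality with $\y=\f(\x)$ has only finitely many solutions for almost every $\x\in X$. If no set is mentioned, then $X=U$.
\end{defn}

Property \pG\ is known as Groshev type for convergence. Properties \pK\ and \pKx\ are the convergence cases of the theorems of Khintchine and Gallagher.

Maps that are non-degenerate in $\R^n$ are well understood. Kleinbock and Margulis \cite{KM} proved that they are strongly extremal. Bernik, Kleinbock and Margulis \cite{BKM} obtained \pG\ and \pGx, and Beresnevich \cite{B} obtained \pG\ independently. Property \pK\ is due to Beresnevich and Yang \cite{BY}. Property \pKx\ was proved recently by Beresnevich, Datta and Yang \cite{BDY} and by Chow, Srivastava, Technau and Yu \cite{CSTY}.

In the degenerate case arithmetic conditions are needed. Kleinbock \cite{K1,K2} showed that extremality and strong extremality pass from an affine subspace $L$ to its non-degenerate submanifolds. He gave criteria for both in terms of exterior powers, and made them explicit for hyperplanes; see also Zhang \cite{Z}. Simmons (unpublished) and Huang \cite{H} proved that $L$ is extremal exactly when $w(L)\le1$.

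The corresponding Khintchine-type problems were posed in \cite[\S6.5]{BBKM} and \cite[\S6.3]{K1}. After work on lines through the origin \cite{BBDD}, Ghosh \cite{G1} proved \pG\ for hyperplanes with $w(L)<1$, and asked whether this condition is optimal. He later treated the multiplicative problem for hyperplanes \cite{G2}, and proved \pG\ for non-degenerate submanifolds of affine subspaces under conditions on exterior powers \cite{G3}. Huang \cite{H} proved \pK\ for affine subspaces with $w(L)<1$. In \cite{CSTY}, property \pKx\ is proved for affine subspaces satisfying a condition called Hypothesis~D, and is conjectured for their non-degenerate submanifolds.

In all of these results $L_\x$ is constant almost everywhere. For a general smooth map it can be a proper subspace, varying with $\x$, on a nowhere dense set of positive measure. Our main result makes no assumption on $\f$ beyond smoothness.

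\begin{thm}\label{main}
Every $C^\infty$ map $\f:U\to\R^n$ has properties \pG\ and \pK\ on the set $\{\x:w(L_\x)<1\}$, and properties \pGx\ and \pKx\ on the set $\{\x:w^\times(L_\x)<1\}$.
\end{thm}

This proves the conjecture in \cite[\S1.3]{CSTY}. Indeed, under Hypothesis~D any $e$ coordinates can serve as the free variables on $L$, and for some $\gamma<1$ one has $\|F\|_L\gg(\|\q''\|^e\,\Pi_+(\q''))^{-\gamma}$ whenever $\q''\ne0$. Choosing as free variables those with the largest $|q_i|$ gives $w^\times(L)\le\gamma$.

The hypothesis of Theorem \ref{main} is mild. By the Borel--Cantelli lemma, almost every $\uu\in\R^n$ satisfies $|\q\cdot\uu|\gg_\ep\|\q\|\,\Pi_+(\q)^{-1-\ep}$, and then $w^\times(L)\le1-1/n$ for every $L$ containing the direction $\uu$. Hence, by Fubini's theorem, almost every linear image of any smooth manifold of positive dimension has all four properties, and so do all translates of that image.

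We can also compute the exponents of almost every point.

\begin{thm}\label{exponents}
For every $C^\infty$ map $\f$ and almost every $\x\in U$,
\[w(\f(\x))=\max\{1,w(L_\x)\},\qquad w^\times(\f(\x))=\max\{1,w^\times(L_\x)\}.\]
In particular, a smooth manifold is strongly extremal if and only if $w^\times(L_\x)\le1$ almost everywhere. An affine subspace $L$ is strongly extremal if and only if $w^\times(L)\le1$.
\end{thm}

So exterior powers are not needed in the criterion for strong extremality either. If $w_H(L_\x)>1$ on a set of positive measure, the corresponding properties fail there; for \pK\ and \pKx\ this follows by transference, see \cite[\S1]{KM}. Only the critical value $w_H=1$ remains.

The condition $w_H(L)<1$ says that $H(\q)\|F\|_L\gg\|\q\|^\ep$ for some $\ep>0$. In Theorem \ref{main}, no function growing more slowly than every power can take the place of $\|\q\|^\ep$.

\begin{thm}\label{optimal}
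Let $n\ge2$, and let $\xi:\N\to[1,\infty)$ satisfy $\xi(h)=h^{o(1)}$. There are a smooth graph $\f:\R^{n-1}\to\R^n$ and a set $X$ of positive measure such that
\[\Pi_+(\q)\,\|F\|_{L_\x}\gg\xi(\|\q\|)\qquad(\x\in X,\ F\in\La,\ \q\ne0),\]
and $\f$ has none of the four properties on $X$.
\end{thm}

For non-degenerate submanifolds of a fixed subspace one can go into the critical case. Consider the ranges $[0,1],(1,2],(2,4],\dots$. Divide $\Z^n$ into \emph{blocks} according to the range containing $\|\q\|$ if $H$ is standard, and according to the ranges containing $|q_1|,\dots,|q_n|$ if $H$ is multiplicative. Put
\[\eta_{\mathcal B}=\inf\{H(\q)\|F\|_L:\ 0\ne F\in\La,\ \q\in\mathcal B\},\qquad
\Sigma_H(L,s)=\sum_{\text{blocks }\mathcal B}\eta_{\mathcal B}^{-s}.\]

\begin{thm}\label{critical}
\begin{enumerate}
\item[(a)] Let $\f$ be $l$-non-degenerate in $L$. Suppose that $\Sigma_H(L,s)<\infty$ for some $s>0$ with $s(l-1)<1$. Then $\f$ has property \pG\ if $H$ is standard, and property \pGx\ if $H$ is multiplicative.
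\item[(b)] For each $l\ge2$ there is a hyperplane $L\subset\R^{l+1}$ such that $\Sigma_H(L,s)<\infty$ for both heights whenever $s(l-1)>1$, and such that some polynomial curve, $l$-non-degenerate in $L$, does not have property \pG.
\end{enumerate}
\end{thm}

The hyperplane in (b) itself has \pG\ and \pGx, by (a) with $l=1$. Thus \emph{there is a plane in $\R^3$ which is of Groshev type for convergence and contains a parabola which is not}. The inheritance principle of \cite{K1} therefore does not extend to Groshev type; compare \cite[\S6.3]{K1}.

Section 2 reduces Theorems \ref{main} and \ref{exponents} to one theorem and two claims. The claims are proved in Section 3. Section 4 contains the non-divergence estimate, and Section 5 applies it. Theorems \ref{optimal} and \ref{critical} are proved in Section 6.

\section{Reduction to Borel--Cantelli}

Fix one of the two heights $H$. It is enough to work in a fixed closed cube $B\subset U$. Implied constants may depend on $\f$, on $B$ and on other fixed parameters, but never on the box $\bQ$ defined next.

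\begin{defn}
A box is a tuple $\bQ=(Q_1,\dots,Q_n)$ with $Q_i\in\{1,2,4,\dots\}$. If $H$ is standard we require all $Q_i$ to be equal. We write
\[Q=\max_iQ_i,\qquad\Pi=\prod_iQ_i,\]
and denote by $\La(\bQ)$ the set of non-zero $F\in\La$ with $|q_i|\le Q_i$ for all $i$.
\end{defn}

We have $Q\le\Pi\le Q^n$, and $\sum_\bQ\Pi^{-\ep}<\infty$ for every $\ep>0$. Let $\bQ(\q)$ be the smallest box with $|q_i|\le Q_i$ for all $i$. It satisfies $H(\q)\le\Pi\le2^nH(\q)$, and the fibres of $\q\mapsto\bQ(\q)$ are the blocks.

Call $\x$ \emph{regular} if $\nabla f_i(\x)\ne0$ for some $i$ (when $H$ is standard), or for every $i$ (when $H$ is multiplicative). For a smooth function $g$, the set where $g=0$ and $\nabla g\neq0$ is null. Applying this to the derivatives of $f_i$, we see that for almost every $\x$,
\begin{equation}\label{reg}
y_i\text{ is not constant on }L_\x\ \Longrightarrow\ \nabla f_i(\x)\ne0.
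\end{equation}

As in \cite{BKM} and \cite{G1}, we separate the functions $F\circ\f$ by the size of their gradient. The difficult ones satisfy
\begin{equation}\label{system}
|F(\f(\x))|\le\Pi^{-1+\sigma},\qquad\|\nabla(F\circ\f)(\x)\|\le Q^{3/4}.
\end{equation}
Part (b) below says that at a typical point this happens only when $F$ is small on the whole osculating subspace.

\begin{thm}\label{key}
The following hold for almost every $\x\in B$.
\begin{enumerate}
\item[(a)] Let $w>\max\{1,w_H(L_\x)\}$. For all but finitely many $\bQ$, no $F\in\La(\bQ)$ satisfies $|F(\f(\x))|\le\Pi^{-w}$.
\item[(b)] Suppose that $\x$ is regular and $w_H(L_\x)\le1$. For every $\gamma>0$ there is $\sigma>0$ such that, for all but finitely many $\bQ$, each solution $F\in\La(\bQ)$ of \eqref{system} satisfies $\|F\|_{L_\x}\le\Pi^{-1+\gamma}$.
\end{enumerate}
\end{thm}

Let $\cG(\bQ,\sigma)$ be the set of $\x\in B$ at which \eqref{system} has no solution in $\La(\bQ)$. We need two further estimates.

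\begin{claim}\label{cl1}
If $Q$ is large, $\|\q\|\le Q$ and $\delta\geq0$, then
\[|\{\x\in B:\di{\q\cdot\f(\x)}<\delta,\ \|\nabla(\q\cdot\f)(\x)\|>Q^{3/4}\}|\ll\delta.\]
\end{claim}

\begin{claim}\label{cl2}
Let $0<\sigma<1$ and $T\ge\Pi^{1-\sigma}$. The set of $\x\in\cG(\bQ,\sigma)$ for which some integer $k\in[T,2T)$ satisfies $\di{kf_i(\x)}\le1/Q_i$ for all $i$ has measure $O(T/\Pi)$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{exponents}]
The lower bounds follow from Dirichlet's theorem and from $\f(\x)\in L_\x$. The upper bounds follow from Theorem \ref{key}(a) with $\bQ=\bQ(\q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=\{\x\in B:w_H(L_\x)<1\}$, and take $\x\in X$. By Dirichlet's theorem $L_\x$ is not a point, and if $H$ is multiplicative then no coordinate is constant on $L_\x$. By \eqref{reg}, almost every $\x\in X$ is therefore regular. Choose $\gamma>0$ with $w_H(L_\x)<1-2\gamma$. Then $\|F\|_{L_\x}\gg_\x\Pi^{-1+2\gamma}$ on $\La(\bQ)$. So by Theorem \ref{key}(b), for almost every $\x\in X$ there is a rational $\sigma\in(0,1)$ such that
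\begin{equation}\label{good}
\x\in\cG(\bQ,\sigma)\quad\text{for all but finitely many }\bQ.
\end{equation}

Consider \pG\ and \pGx, putting $\Psi(\q)=\psi(\|\q\|)$ in the first case. In both cases $\Psi$ is summable, and monotonicity gives $\Psi(\q)\ll1/H(\q)$. Let $\bQ=\bQ(\q)$. By Claim \ref{cl1} and the Borel--Cantelli lemma, almost every $\x$ admits only finitely many solutions $\q$ with gradient larger than $Q^{3/4}$. Any other large solution gives a solution of \eqref{system}, and \eqref{good} allows only finitely many of these.

For \pK, put $\ep_t=2^t\psi(2^t)^n+t^{-2}$, so that $\sum_t\ep_t<\infty$. For large $t$ take the box with the largest $Q$ such that $Q^n\le2^t/\ep_t$. Every solution $k\in[2^t,2^{t+1})$ satisfies $\di{kf_i(\x)}\le1/Q$ for all $i$.

For \pKx, put $\ep_t=2^t\psi(2^t)+t^{-n-1}$, so that $\sum_tt^{n-1}\ep_t<\infty$. For large $t$ take the $O(t^{n-1})$ boxes for which $\Pi$ is the largest power of $2$ not exceeding $2^{t-n}/\ep_t$. Every solution $k\in[2^t,2^{t+1})$ satisfies $\di{kf_i(\x)}\le1/Q_i$, for all $i$, for one of these boxes. To find it, round each $1/\di{kf_i(\x)}$ down to a power of $2$, and then decrease these powers until their product is $\Pi$.

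In both cases the boxes have $\Pi\asymp2^t/\ep_t$. So $\Pi\to\infty$, and for fixed $\sigma$ we have $2^t\ge\Pi^{1-\sigma}$ when $t$ is large. By Claim \ref{cl2} with $T=2^t$, each box accounts for a subset of $\cG(\bQ,\sigma)$ of measure $O(\ep_t)$. Now apply the Borel--Cantelli lemma for each rational $\sigma$, and use \eqref{good}.
\end{proof}

\section{Establishing Claims \ref{cl1} and \ref{cl2}}

Both arguments use only the boundedness of the second derivatives of $\f$, and both follow known lines. The first is a simple case of \cite[Theorem 1.3]{BKM}. The second combines the linearization of \cite{BY} with Poisson summation, as in \cite{SST,CSTY}.

\begin{proof}[Proof of Claim \ref{cl1}]
We may assume $\delta\le1/2$. Divide $B$ into cubes of side $r\asymp Q^{-1/2}$. On each of them the gradient of $\q\cdot\f$ varies by $O(Q^{1/2})$. So if a cube meets our set, there are $j$ and $K>Q^{3/4}$ such that $K/2\le|\partial_j(\q\cdot\f)|\le2K$ throughout the cube. On a segment of the cube parallel to the $j$-th axis, $\q\cdot\f$ is monotone and comes within $\delta$ of $O(Kr+1)=O(Kr)$ integers. Each integer accounts for a length of at most $4\delta/K$. The total is $O(\delta r)$, and Fubini's theorem finishes the proof.
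\end{proof}

\begin{proof}[Proof of Claim \ref{cl2}]
Put $Z=(T/Q)^{1/2}$, and divide $B$ into cubes $J$ of side comparable to $Z/T$. Suppose $J$ contains a point $\x_0\in\cG(\bQ,\sigma)$. For $\x\in J$ and $k\in[T,2T)$ put $\uu=k(\x-\x_0)$. Then $\|\uu\|\ll Z$, and
\[kf_i(\x)=\ell_i(k,\uu)+O(1/Q),\quad\text{where}\quad\ell_i(k,\uu)=kf_i(\x_0)+\uu\cdot\nabla f_i(\x_0).\]
Fix an even Schwartz function $\varphi\ge0$ which is at least $1$ on a sufficiently long interval about $0$, and whose Fourier transform is supported in $(-1,1)$. The part of our set lying in $J$ has measure at most
\[T^{-d}\sum_{k\in\Z}\sum_{\mathbf a\in\Z^n}\int_{\R^d}\varphi\Big(\frac kT\Big)\prod_j\varphi\Big(\frac{u_j}Z\Big)\prod_i\varphi\big(Q_i(\ell_i(k,\uu)-a_i)\big)\,d\uu.\]
By Poisson summation in $\mathbf a$ and in $k$, this equals
\[\Big(\frac ZT\Big)^d\,\frac T\Pi\,\sum_{F\in\La}\widehat\varphi\big(TF(\f(\x_0))\big)\prod_j\widehat\varphi\big(Z\,\partial_j(F\circ\f)(\x_0)\big)\prod_i\widehat\varphi\Big(\frac{q_i}{Q_i}\Big).\]
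We have $1/T\le\Pi^{-1+\sigma}$ and $1/Z\le Q^{1/2}$. So a non-zero term with $F\ne0$ would give a solution of \eqref{system} in $\La(\bQ)$ at $\x_0$. Hence only $F=0$ contributes, and the bound is $O(|J|\,T/\Pi)$. It remains to sum over $J$.
\end{proof}

\section{Quantitative non-divergence}

We use the good functions of \cite{KM}, defined here with cubes.

\begin{defn}
A continuous function $g$ on a closed cube $B$ is $(C,\al)$-good if, for every subcube $J$ and every $\ep>0$,
\[|\{\x\in J:|g(\x)|<\ep\sup\nolimits_J|g|\}|\le C\ep^\al|J|.\]
\end{defn}

We always take $C\geq1$. A continuous supremum of absolute values of $(C,\al)$-good functions is $(C,\al)$-good. If $J$ is one of the $2^d$ dyadic children of a subcube $\widehat J$, the definition gives
\begin{equation}\label{child}
\sup\nolimits_J|g|\ge\kappa\sup\nolimits_{\widehat J}|g|,\qquad\kappa=(2^dC)^{-1/\al}.
\end{equation}
The next lemma is a version of \cite[Proposition 3.4]{KM}. We give a proof because the exponent $1/l$ is needed in Theorem \ref{critical}.

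\begin{lemma}\label{goodlemma}
Let $\mathcal E$ be a finite-dimensional space of smooth functions near $\x_1\in\R^d$, and let $l\geq1$. Suppose that no non-zero $g\in\mathcal E$ has zero $l$-jet at $\x_1$. Then there are $C$ and a cube centred at $\x_1$ on which every $g\in\mathcal E$ is $(C,1/l)$-good.
\end{lemma}

By scaling, polynomials of degree at most $l$ are therefore $(C,1/l)$-good on every cube, with $C=C(d,l)$.

\begin{proof}
Fix a norm on $\mathcal E$. Near $\x_1$, the $l$-jet of $g$ has size $\gg\|g\|$. Take $g\neq0$ and a cube of side $r$ near $\x_1$. Rescale it to the unit cube centred at $0$, so that $g$ becomes a function $\tilde g$. Let $P=P_0+\dots+P_l$ be the Taylor polynomial of $\tilde g$ at $0$, split into homogeneous parts. Let $\|P_j\|$ be the maximum of $|P_j|$ on the unit sphere. Then
\[\max_j\|P_j\|\gg r^l\|g\|,\qquad\|\tilde g-P\|_{C^l}\ll r^{l+1}\|g\|.\]
Normalize so that $\max_j\|P_j\|=1$. Then $\|\tilde g-P\|_{C^l}\ll r$ and $\sup|\tilde g|\ll1$.

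Let $A=A(d,l)$ be large, and choose $j$ to maximize $A^j\|P_j\|$. Then $\|P_j\|\ge A^{-l}$, and $\|P_i\|\le\|P_j\|/A$ for $i>j$. Take a unit vector $\uu$ with $|P_j(\uu)|=\|P_j\|$. On the unit cube,
\[\partial_\uu^j\tilde g=j!\,P_j(\uu)+O_{d,l}(\|P_j\|/A)+O(r).\]
So $|\partial_\uu^j\tilde g|\ge A^{-l}/2$ if $r$ is small. If $j=0$ we are done. Otherwise the one-variable sublevel estimate shows that $\{|\tilde g|<\ep\}$ meets each line parallel to $\uu$ in length $O(\ep^{1/j})$. Now apply Fubini's theorem.
\end{proof}

For the rest of this section, $\La$ is any lattice in a Euclidean space $\V$ of dimension $k$, with norm $|\cdot|$. For a subspace $V$ spanned by lattice vectors, $D(V)$ is the covolume of $V\cap\La$ in $V$. Given linear functionals $\phi_\x$ on $\V$, put
\[c_V(\x)=D(V)\,\sup\{|\phi_\x(v)|:v\in V,\ |v|\le1\}.\]

\begin{thm}\label{qnd}
Let $S$ be a finite set of non-zero vectors of $\La$ of length at most $1$, and let $B\subset\R^d$ be a closed cube. Assume that
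\begin{enumerate}
\item for every $v\in\V$, the function $\x\mapsto\phi_\x(v)$ is $(C,\al)$-good on $B$;
\item $\sup_Bc_V\ge\rho>0$ for every $V$ spanned by a non-empty subset of $S$.
\end{enumerate}
Then for $0<\al'<\al$ and all $\ep>0$,
\[|\{\x\in B:|\phi_\x(v)|<\ep\text{ for some }v\in S\}|\le C'(\ep/\rho)^{\al'}|B|,\]
where $C'$ depends only on $d,k,C,\al,\al'$.
\end{thm}

This is modelled on \cite[Theorem 5.2]{KM}. A direct application of that theorem, or of its refinement in \cite{K2}, divides the exponent by a factor depending on the rank. We avoid this loss by means of the following inequality, which is a relative of the covolume inequality in \cite{EMM}.

\begin{lemma}\label{subadd}
If $V$ and $W$ are spanned by non-empty subsets of $S$, then $c_{V+W}\le c_V+c_W$.
\end{lemma}

\begin{proof}
Let $\vz$ be the exterior product of a basis of $V\cap W\cap\La$, with $\vz=1$ if $V\cap W=0$. Extend this basis to a basis of $V\cap\La$. Project the added vectors orthogonally to $(V\cap W)^\perp$, and let $\vv$ be the exterior product of the projections. Define $\vw$ in the same way from $W$. The number $|\vv|$ is the covolume of the projection of $V\cap\La$. That lattice contains a spanning set of vectors of length at most $1$, so $|\vv|\le1$. Likewise $|\vw|\le1$.

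Let $\iota$ denote contraction with $\phi_\x$. Then $c_V=|\iota(\vz\wedge\vv)|$ and $c_W=|\iota(\vz\wedge\vw)|$. The two terms of $\iota(\vz\wedge\vw)=\iota\vz\wedge\vw\pm\vz\wedge\iota\vw$ are orthogonal, so $|\vz\wedge\iota\vw|\le c_W$. Finally, $\vz\wedge\vv\wedge\vw$ represents a subgroup of finite index in $(V+W)\cap\La$. Since $\vv$ and $\vw$ are decomposable,
\[c_{V+W}\le|\iota(\vz\wedge\vv\wedge\vw)|\le|\iota(\vz\wedge\vv)|\,|\vw|+|\vv|\,|\vz\wedge\iota\vw|\le c_V+c_W.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{qnd}]
Consider a cube $B$ and a finite family $\cF$ of non-zero subspaces of dimension at most $k$, closed under sums. Suppose we are given non-negative $(C,\al)$-good functions $c_V$ on $B$, for $V\in\cF$, with
\[c_{V+W}\le c_V+c_W\qquad\text{and}\qquad\sup\nolimits_Bc_V\ge1.\]
Let $\Phi_k(\ep)$ be the supremum, over all such data, of the proportion of $B$ on which some $c_V$ is less than $\ep$. In the situation of the theorem we have $c_{\R v}(\x)\le|\phi_\x(v)|$ for $v\in S$. So by Lemma \ref{subadd} it suffices to prove that $\Phi_k(\ep)\le K_k\ep^{\al'}$ for some constant $K_k$. We use induction on $k$, starting from $\Phi_0=0$.

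Fix $t\in(0,1)$ so small that $t'=\kappa2^{-k}t$ satisfies $Ct^\al\le(t')^{\al'}/2$. This is possible because $\al'<\al$. Call $V\in\cF$ \emph{low} on a dyadic subcube $J$ of $B$ if
\[\sup\nolimits_Jc_V<2^{\dim V-k}\,t.\]
If $V$ and $W$ are low on $J$, so is $V+W$. Indeed, either it equals one of them, or its dimension exceeds both of theirs. Let $V_J$ be the largest low subspace, or $0$ if there is none. Then $V_B=0$, and $V_J\supset V_{\widehat J}$, where $\widehat J$ is the parent of $J$.

Call $J$ a \emph{jump} if $V_J\ne V_{\widehat J}$. Almost every point lies in at most $k$ jumps, so their total measure is at most $k|B|$. Let $V_*$ be the largest member of $\cF$. The jumps with $V_J=V_*$ have disjoint interiors and lie in $\{c_{V_*}<t\}$. Their total measure is thus at most $Ct^\al|B|$.

For a jump $J$, the family
\[\cF_J=\{W\in\cF:\ W\subset V_J,\ W\not\subset V_{\widehat J}\}\]
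is closed under sums. None of its members is low on $\widehat J$, so $\sup_Jc_W\ge t'$ for all $W\in\cF_J$ by \eqref{child}. If $V_J\ne V_*$, its members have dimension at most $k-1$.

Now let $\ep\le t'$ and $c_W(\x)<\ep$. By continuity, $W\subset V_J$ for all small dyadic cubes $J$ containing $\x$. A largest dyadic cube $J\ni\x$ with $W\subset V_J$ is a jump, and $W\in\cF_J$. Summing over the jumps gives
\[\Phi_k(\ep)\le k\,\Phi_{k-1}(\ep/t')+Ct^\al\,\Phi_k(\ep/t').\]
Put $K_k=\max(1,2kK_{k-1})\,(t')^{-\al'}$. The bound $\Phi_k(\ep)\le K_k\ep^{\al'}$ is trivial for $\ep\ge t'$. By the last inequality it passes from $\ep/t'$ to $\ep$. Hence it holds for all $\ep>0$.
\end{proof}

\section{Theorem \ref{key}}

We return to affine functions, and first verify hypothesis (2) of Theorem \ref{qnd}. Fix a box $\bQ$, a compact set $Y\subset\R^n$ and a point $\y_0\in Y$. Write $[\q]=\max_i|q_i|/Q_i$. Let $N$ be a Euclidean norm on $\R^n$ such that
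\[[\q]/(4n)\le N(\q)\le\Theta\,[\q].\]
The basic example, with $\Theta=1$, is $N_0(\q)=\frac1{4n}\big(\sum_i(q_i/Q_i)^2\big)^{1/2}$. Give $\V$ the Euclidean norm
\begin{equation}\label{norm}
|F|^2=\big(F(\y_0)/\Pi^2\big)^2+N(\q)^2.
\end{equation}
Put $\|F\|_Y=\sup_Y|F(\y)|$. For a non-zero rational subspace $V\subset\V$, let
\[c_V^*=D(V)\sup_{0\ne F\in V}\|F\|_Y/|F|.\]
If $\phi_\x$ is evaluation at a point which runs through $Y$, then $c_V^*=\sup c_V$. The estimate for $c_V^*$ depends on whether $V$ contains the constant function $1$.

\begin{lemma}\label{covol}
The following hold with constants depending only on $n$.
\begin{enumerate}
\item[(a)] If $1\in V$, then $c_V^*\gg\min\{1,N(\ee_i)\}\,Q_i/\Pi$ for every $i$. In particular $c_V^*\gg1/\Pi$.
\item[(b)] If $1\notin V$ and $V$ meets $\La(\bQ)$, then there is $F\in V\cap\La(\bQ)$ such that, with $\tau=\Pi/H(\q)\ge1$,
\[D(V)\gg\frac1\tau,\qquad c_V^*\gg\min\Big\{1,\ \frac{\tau^{1/n}H(\q)\|F\|_Y}{\Theta\,\Pi}\Big\}.\]
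\end{enumerate}
\end{lemma}

Part (b) is the step that removes exterior powers. For the standard height this was done by Simmons and in \cite[Lemma 3.4]{SY}, as reported in \cite{H}; see \cite{DS} for fixed weights. We need a version that is uniform over all boxes.

\begin{proof}
(a) Consider the map $F\mapsto(q_j)_{j\ne i}$ on $V\cap\La$. Its kernel is $\Z1$ or $\Z1+\Z y_i$, with covolume $\Pi^{-2}$ or $N(\ee_i)\Pi^{-2}$ respectively. Its image is a subgroup of $\Z^{n-1}$, and a basis of the image has a non-zero integer maximal minor. By the Cauchy--Binet formula, the quotient by the kernel has covolume $\gg\prod_{j\ne i}Q_j^{-1}=Q_i/\Pi$. It remains to note that $\|1\|_Y/|1|=\Pi^2$.

(b) The map $F\mapsto\q$ is injective on $V$. Choose a non-zero $F\in V\cap\La$ with $[\q]$ minimal, and write $[\q]=1/\lambda$. Then $\lambda\ge1$, so $F\in\La(\bQ)$. Put
\[\mu=\prod_i\min(\lambda,Q_i)\le\lambda^n.\]
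For either height, $H(\q)\le\prod_i\max(1,Q_i/\lambda)=\Pi/\mu$. Thus $\mu\le\tau$.

Some translate of the ball of radius $1/2$ in $V$ contains $\gg1/D(V)$ lattice points. Hence so does the unit ball. The vectors $\q$ of these points lie in $\prod_i[-4nQ_i,4nQ_i]$, and are $1/\lambda$-separated for $[\,\cdot\,]$. The integers in $[-4nQ_i,4nQ_i]$ can be divided into $O(\min(\lambda,Q_i))$ sets of diameter less than $Q_i/\lambda$. So there are $O(\mu)$ such points, and $D(V)\gg1/\mu\ge1/\tau$.

Finally, $|F|\le\|F\|_Y/\Pi^2+\Theta/\lambda$. Therefore
\[c_V^*\gg\frac1\mu\min\Big\{\Pi^2,\frac{\lambda\|F\|_Y}\Theta\Big\}.\]
Here $\Pi^2/\mu\ge1$, and $\lambda/\mu\ge\mu^{1/n-1}\ge\tau^{1/n-1}=\tau^{1/n}H(\q)/\Pi$.
\end{proof}

The functions $F\circ\f$ need not be good. We get round this by working on cubes whose side is a small negative power of $\Pi$. On these, $\f$ can be replaced by a polynomial.

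\begin{proof}[Proof of Theorem \ref{key}]
Fix integers $l,M\ge1$ and rationals $w>v\ge1$. Put
\[\|F\|_\x=\max_{|\nu|\le l}|\partial^\nu(F\circ\f)(\x)|.\]
Let $X$ be the set of $\x\in B$ such that $L_\x$ is already spanned by the derivatives of order at most $l$, and
\[\|F\|_\x\ge M^{-1}H(\q)^{-v}\qquad(0\ne F\in\La).\]
For $\x\in X$ we have $\|F\|_\x\asymp_\x\|F\|_{L_\x}$. Every $\x$ with $w_H(L_\x)<v$ belongs to such a set $X$, with $l$ depending only on $\x$. There are countably many of these sets, so we may treat them one at a time.

Fix $\beta>0$, to be chosen below, and an integer $m\ge l+(w+2)/\beta$. Let $\bQ$ be a large box, put $r=\Pi^{-\beta}$, and divide $B$ into cubes of side comparable to $r$. Let $J$ be one of these cubes which meets $X$, and choose $\x_0\in J\cap X$. Let $P$ be the Taylor polynomial of $\f$ of degree $m$ at $\x_0$. Set
\[Y=P(J),\qquad\y_0=\f(\x_0),\qquad\phi_\x(F)=F(P(\x)).\]
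By Lemma \ref{goodlemma}, hypothesis (1) of Theorem \ref{qnd} holds on $J$ with $\al=1/m$. We take $\al'=1/(2m)$.

For $F\in\La(\bQ)$, the derivatives of $F\circ\f-F\circ P$ of orders $0,\dots,l$ are $O(Qr^{m-l})=O(\Pi^{-w-1})$ on $J$. On $X$ this is negligible compared with $\|F\|_\x$. Markov's inequality for the polynomial $F\circ P$ therefore gives
\begin{equation}\label{markov}
\|F\|_Y\gg r^l\|F\|_\x\qquad(F\in\La(\bQ),\ \x\in J\cap X).
\end{equation}
In particular $H(\q)\|F\|_Y\gg r^l\Pi^{1-v}$. So for $V$ as in Lemma \ref{covol}(b), there is $\tau\ge1$ with
\begin{equation}\label{two}
D(V)\gg1/\tau,\qquad c_V^*\gg\min\{1,\ \Theta^{-1}r^l\tau^{1/n}\Pi^{-v}\}.
\end{equation}

\emph{Part} (a). Take $\beta=(w-v)/(2l)$ and $N=N_0$. Let $S$ consist of the $F\in\La(\bQ)$ with $|F(\f(\x))|\le\Pi^{-w}$ for some $\x\in J$. These have $F(\y_0)=O(Q)$, and hence $|F|\le1$. By Lemma \ref{covol}(a) and \eqref{two}, hypothesis (2) of Theorem \ref{qnd} holds with $\rho\gg r^l\Pi^{-v}$. Apply that theorem with $\ep=2\Pi^{-w}$, and sum over $J$. The points of $X$ at which (a) fails for the box $\bQ$ lie in a set of measure $O(\Pi^{-\al'(w-v)/2})$. This is summable over $\bQ$.

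\emph{Part} (b). It is enough to prove the assertion for each rational $\gamma\in(0,1)$, with $\|F\|_\x$ in place of $\|F\|_{L_\x}$. Take
\[\beta=\frac\gamma{2n(l+3)},\qquad v=1+\beta,\qquad w=2,\qquad\sigma=\beta/2.\]
Add to the definition of $X$ the condition $\|\nabla f_i(\x)\|\ge1/M$, for some $i$ if $H$ is standard and for every $i$ if $H$ is multiplicative. In either case there are $i$ and $j$ such that $Q_i=Q$ and the vector $\uu=\partial_j\f(\x_0)$ has $|u_i|\ge1/M$.

Let $S$ consist of the $F\in\La(\bQ)$ which, at some $\x\in J\cap X$, satisfy both \eqref{system} and $\|F\|_\x>\Pi^{-1+\gamma}$. Since $Qr\ge Q^{3/4}$, every $F\in S$ has $|\q\cdot\uu|\le C_1Qr$ for a constant $C_1$. Define
\[N(\q)^2=N_0(\q)^2+\Big(\frac{\q\cdot\uu}{2C_1Qr}\Big)^2.\]
Then $|F|\le1$ on $S$. We may take $\Theta\ll1/r$, and we have $N(\ee_i)\gg1/(Qr)$.

Let $V$ be spanned by a non-empty subset of $S$. We show that $c_V^*\gg\Pi^{-1+\beta}$, in three cases.
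\begin{enumerate}
\item If $1\in V$, then Lemma \ref{covol}(a) gives $c_V^*\gg1/(r\Pi)=\Pi^{-1+\beta}$.
\item If $1\notin V$ and $\tau\ge\Pi^{\gamma/2}$, then \eqref{two} gives
\[c_V^*\gg\Pi^{-1-(l+2)\beta+\gamma/(2n)}=\Pi^{-1+\beta}.\]
\item If $1\notin V$ and $\tau<\Pi^{\gamma/2}$, take any $F\in S\cap V$. By \eqref{markov} and \eqref{two},
\[c_V^*\ge D(V)\|F\|_Y\gg\Pi^{-\gamma/2}\,r^l\,\Pi^{-1+\gamma}\ge\Pi^{-1+\beta}.\]
\end{enumerate}
Apply Theorem \ref{qnd} with $\ep=2\Pi^{-1+\sigma}$, and sum over $J$. The exceptional points of $X$ for the box $\bQ$ lie in a set of measure $O(\Pi^{-\al'\beta/2})$. This too is summable, and the Borel--Cantelli lemma completes the proof of both parts.
\end{proof}

\section{The critical exponent}

\begin{proof}[Proof of Theorem \ref{critical}(a)]
Index the blocks by boxes. The numbers $\eta_\bQ$ are positive and tend to infinity, so $w_H(L)\le1$. By Dirichlet's theorem $L$ is not a point, and if $H$ is multiplicative then no coordinate is constant on $L$. So almost every $\x$ is regular.

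By Lemma \ref{goodlemma}, we may work on a cube $B$ on which all the functions $F\circ\f$ are $(C,1/l)$-good, and whose image $Y=\f(B)$ spans $L$. Then $\|F\|_Y\asymp\|F\|_L$. In the standard case put $\Psi(\q)=\psi(\|\q\|)$. Define
\[\ep_\bQ=\Pi\cdot\max\{\Psi(\q):\bQ(\q)=\bQ\}.\]
Monotonicity and Cauchy condensation give $\sum_\bQ\ep_\bQ<\infty$. Let
\[S_\bQ=\{F\in\La(\bQ):\|F\|_L\le\Pi^{-1+1/(2n)}\}.\]
By Claim \ref{cl1} and Theorem \ref{key}(b), at almost every point all but finitely many solutions belong to $S_{\bQ(\q)}$. So it suffices to show that $\sum_\bQ|E_\bQ|<\infty$, where
\[E_\bQ=\{\x\in B:|F(\f(\x))|<\ep_\bQ/\Pi\text{ for some }F\in S_\bQ\}.\]

We first check that $1\notin\operatorname{span}S_\bQ$ for large $\bQ$. Choose $i$ such that $Q_i=Q$ and $y_i$ is not constant on $L$. If $1$ lies in the span, then the map $F\mapsto(q_j)_{j\ne i}$ is not injective on the span. So there are linearly independent $F_1,\dots,F_m\in S_\bQ$ whose images form a minimal dependent family. By Cramer's rule, the images satisfy a non-trivial relation whose coefficients $a_1,\dots,a_m$ are minors of their coordinate matrix. These are integers of size $O(\Pi/Q)$. The function $G=a_1F_1+\dots+a_mF_m$ is then a non-zero element of $\Z1+\Z y_i$, and
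\[\|G\|_L\ll\Pi^{1/(2n)}/Q\le\Pi^{-1/(2n)}.\]
For large $\bQ$ this is impossible, since $1$ and $y_i$ are independent on $L$.

Use the norm \eqref{norm} with $N=N_0$. For large $\bQ$, the elements of $S_\bQ$ have length at most $1$. Put
\[\tilde\eta_\bQ=\min_{\bQ'\le\bQ}(\Pi/\Pi')^{1/n}\,\eta_{\bQ'},\]
where boxes are ordered coordinatewise. The choice $\bQ'=(1,\dots,1)$ shows that $\tilde\eta_\bQ\ll\Pi$. Hence Lemma \ref{covol}(b) gives $c_V^*\gg\tilde\eta_\bQ/\Pi$ for every $V$ spanned by a non-empty subset of $S_\bQ$. Moreover
\[\sum_\bQ\tilde\eta_\bQ^{-s}\le\sum_{\bQ'}\eta_{\bQ'}^{-s}\sum_{\bQ\ge\bQ'}(\Pi'/\Pi)^{s/n}<\infty.\]
The assumption $s(l-1)<1$ says that $\al'=s/(1+s)$ is less than $1/l$. By Theorem \ref{qnd} and H\"older's inequality, summing over large boxes,
\[\sum|E_\bQ|\ll\sum(\ep_\bQ/\tilde\eta_\bQ)^{\al'}\le\Big(\sum\ep_\bQ\Big)^{\al'}\Big(\sum\tilde\eta_\bQ^{-s}\Big)^{1-\al'}<\infty.\qedhere\]
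\end{proof}

Both examples use the same kind of number $\zeta\in(1/2,1)$. We build its continued fraction with all partial quotients equal to $1$, except after a sparse sequence of convergents $a_j/b_j$. After $a_j/b_j$ we put the partial quotient $\lceil b_j^{n-1}/\xi_j\rceil$, where $1\le\xi_j\le b_j^{1/2}$ will be specified. Each $b_j$ can be taken as large as we wish in terms of the earlier choices. We always require $b_j\ge2^{j^2}$ and $b_{j+1}\ge b_j^{n+2}$. Then
\[\vartheta_j:=b_j\zeta-a_j\quad\text{satisfies}\quad|\vartheta_j|\asymp\xi_jb_j^{-n}.\]
Compare an integer $b\ge1$ with the largest denominator of a convergent not exceeding it. The best approximation property of convergents gives
\begin{equation}\label{cf}
b^n\di{b\zeta}\gg b^{n-1}\quad\text{or}\quad b^n\di{b\zeta}\gg\xi_j(b/b_j)^n\ \text{ for some }b_j\le b.
\end{equation}

\begin{proof}[Proof of Theorem \ref{critical}(b)]
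Let $n=l+1$, $\xi_j=j^{l-1}$ and $r_j=1/(j\log(j+1))$. Since $\sum r_j=\infty$, there are $x_j\in[0,1]$ such that every $x\in[0,1]$ satisfies $|x-x_j|\le r_j$ for infinitely many $j$. Write $(x-x_j)^l=\sum_iv_{j,i}x^i$.

Put $\zeta_l=\zeta$. For each $0\le i<l$, choose successively numbers $z_j\in(\vartheta_jv_{j,i}+\Z)/b_j$ with $z_1\in[1,2]$ and $0\le z_{j+1}-z_j<1/b_{j+1}$. Let $\zeta_i=\lim z_j$. Then
\begin{equation}\label{digits}
\di{b_j\zeta_i-\vartheta_jv_{j,i}}\le2b_j/b_{j+1}\le2b_j^{-n-1}\qquad(0\le i\le l).
\end{equation}
Let $L$ be the hyperplane $y_n=\zeta_0+\zeta_1y_1+\dots+\zeta_ly_l$. The curve
\[\f(x)=(x,x^2,\dots,x^l,\ \zeta_0+\zeta_1x+\dots+\zeta_lx^l)\]
is $l$-non-degenerate in $L$.

Let $c>0$ be a small constant and $0\neq F\in\La$. If $\|F\|_L\ge c$, then $H(\q)\|F\|_L\gg\Pi$ for the box $\bQ(\q)$. Otherwise $b=|q_n|\ge1$, and $|q_i|\asymp b$ for all $i$, because $|q_i+\zeta_iq_n|\ll c$ for $1\le i\le l$. This occurs in only $O(1)$ blocks for each dyadic range of $b$. In that case $H(\q)\|F\|_L\gg b^n\di{b\zeta}$ for either height. By \eqref{cf},
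\[\Sigma_H(L,s)\ll_s1+\sum_j\xi_j^{-s},\]
which is finite when $s(l-1)>1$.

On the other hand, \eqref{digits} provides $F_j\in\La$ with $q_n=b_j$, $\|\q\|\ll b_j$ and
\[F_j(\f(x))=\vartheta_j(x-x_j)^l+O(b_j^{-n-1})\qquad(0\le x\le1).\]
When $|x-x_j|\le r_j$ this is $O(\ep_jb_j^{-n})$, where $\ep_j=\xi_jr_j^l=1/(j\log^l(j+1))$. For a large constant $C$, put
\[\psi(h)=C\sum_{j:\ Cb_j\ge h}\ep_jb_j^{-n}.\]
This function is non-increasing, and $\sum_hh^{n-1}\psi(h)\ll\sum_j\ep_j<\infty$. Yet the inequality \pG\ has infinitely many solutions at $\f(x)$ for every $x\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Replace $\xi(h)$ by
\[\sup_{t\in\N}\ \max\{\xi(t),e^{\sqrt{\log t}}\}\min\{1,h/t\}.\]
We may thus assume also that $\xi(h)\ge e^{\sqrt{\log h}}$ and that $\xi(h)/h$ is non-increasing. Take $\xi_j=\xi(b_j)$ and $r_j=1/\lceil\xi_j^2\rceil$. Let $b_j$ grow so fast that $r_{j+1}<4^{-j}r_j$.

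At level $j$, divide $[0,1]$ into intervals $I$ of length $r_j$. The \emph{core} of $I$ is the concentric closed interval of length $(1-4^{-j})r_j$. Let $E$ be the set of points which lie in a core at every level. Then $|E|\ge2/3$.

We construct smooth functions $g_j$ which are constant on each core of level $j$. An interval $I$ of level $j$ meets at most one core of each earlier level. So $g_1+\dots+g_{j-1}$ takes a constant value $c_I$ on $I\cap E$; put $c_I=0$ if $I\cap E$ is empty. Let $t_I$ be the centre of $I$, and choose $z_I\in[0,1/b_j)$ with
\[b_j(c_I+z_I)+\vartheta_jt_I\in\Z.\]
On $I$, let $g_j$ be $z_I$ times a standard cut-off function which equals $1$ on the core and vanishes near the endpoints. Let $g_j=0$ outside $[0,1]$. For each $m$,
\[\sup|g_j^{(m)}|\ll_mb_j^{-1}(4^j/r_j)^m=b_j^{-1+o(1)}.\]
Hence $g=\sum g_j$ is smooth, and all its derivatives of positive order vanish on $E$. With $t=x_1+\dots+x_{n-1}$, define
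\[\f(\x)=(\x,\ \zeta t+g(t)),\qquad X=\{\x\in[0,1]^{n-1}:t\in E\}.\]

Let $\x\in X$. Then $L_\x$ is a translate of the hyperplane $y_n=\zeta(y_1+\dots+y_{n-1})$, so $\|F\|_{L_\x}\gg\max_{i<n}|q_i+\zeta q_n|$. If this maximum is at least $1/2$, the required lower bound is clear. Otherwise $b=|q_n|=\|\q\|$ and $\Pi_+(\q)\asymp b^n$. Then \eqref{cf} gives $\Pi_+(\q)\|F\|_{L_\x}\gg b^n\di{b\zeta}\gg\xi(b)$.

Now put $\y=\f(\x)$ and $\q=(-a_j,\dots,-a_j,b_j)$. Then $\q\cdot\y=\vartheta_jt+b_jg(t)$. By the choice of $z_I$,
\[\di{\q\cdot\y}\le|\vartheta_j|\,r_j+2b_j/b_{j+1}\ll b_j^{-n}/\xi_j.\]
So \pG, and with it \pGx, fails on $X$ for $\psi(k)=k^{-n}(\log2k)^{-2}$.

For the other two properties we use transference \cite[Ch.~V, Theorem II]{C}. It states that if $0<\|\q\|\le b$ and $\di{\q\cdot\y}\le\delta$, where $0<\delta<1$, then some positive integer $k\le nb\,\delta^{(1-n)/n}$ satisfies $\max_i\di{ky_i}\le n\delta^{1/n}$. With $\delta\asymp b_j^{-n}/\xi_j$ this gives integers $k_j\le b_j^{O(1)}$ such that
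\[k_j\max_i\di{k_jy_i}^n\ll\xi_j^{-1/n}.\]
Either $k_j\to\infty$ or $\y$ is rational. In both cases $\max_i\di{ky_i}<\psi(k)$ has infinitely many solutions for $\psi(k)=k^{-1/n}(\log2k)^{-2}$. So \pK\ fails for this $\psi$, and \pKx\ fails for $\psi^n$.
\end{proof}

\section{Conclusion and Open Questions}

Away from the critical exponent, the convergence theory on a smooth manifold is decided by its osculating subspaces. Infinite smoothness is needed for this. With $\xi(h)=h^{1/(3m)}$ and $m\geq2$, the last construction gives a $C^m$ graph whose derivatives of orders $2,\dots,m$ vanish on a set of positive measure. On that set the tangent hyperplanes have $w^\times<1$, while the points have $w>1$. It would be interesting to find the optimal condition on $m$-jets for manifolds of class $C^m$.

Some questions remain at the critical exponent. Theorem \ref{critical} does not decide the endpoint $s(l-1)=1$. We also do not know whether property \pKx\ always passes from an affine subspace with $w^\times(L)=1$ to its non-degenerate submanifolds. Finally, we have not treated the divergence cases, or systems of several linear forms.

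\end{document}
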